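\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers \numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Wi}{\widetilde}
\DeclareMathOperator{\as}{asdim}
\DeclareMathOperator{\Sl}{sl}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}

\begin{document}

\title[Large universal coverings]{On large universal coverings and asymptotic dimension of geometrically finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C23; Secondary 20F69, 20F65, 55M10}

\begin{abstract}
In every dimension $n\ge 4$ we construct a closed manifold $M$ whose universal covering $\Wi M$ has macroscopic dimension $n$ and infinite filling radius but is not hyperspherical, although $\Wi M\times\R$ is hyperspherical. Its fundamental group $\pi$, which is defined for all $n\ge 2$, has a finite $n$-dimensional classifying space and satisfies $\as\pi=\as(\pi\times\Z)=n+1$. Hence the asymptotic dimension of a geometrically finite group can be finite and different from the cohomological dimension, and the Morita formula fails for such groups.
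\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

Gromov proposed several ways to say that an open $n$-manifold is as large as $\R^n$ \cite{Gr1},\cite{Gr3}. One of them uses maps to the unit sphere.

\begin{defin}[\cite{Gr1}]
A complete oriented Riemannian $n$-manifold $V$ is {\em hyperspherical} if for every $\epsilon>0$ there is an $\epsilon$-Lipschitz map $V\to S^n$ of nonzero degree that is constant outside a compact set. It is {\em area-hyperspherical} if there are such smooth maps that are only required to multiply areas by at most $\epsilon$.
\end{defin}

Another one uses the macroscopic dimension: $\dim_{mc}V\le k$ if $V$ has a continuous map to a $k$-dimensional simplicial complex with fibers of uniformly bounded diameter. Both notions were designed as obstructions to positive scalar curvature. A proof of Gromov's conjecture that $\dim_{mc}\Wi M\le n-2$ for closed $n$-manifolds of positive scalar curvature was recently given in \cite{O}; we do not use it.

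For the universal covering of a closed oriented $n$-manifold $M$ there are the implications
$$
\Wi M\text{ is hyperspherical}\ \Rightarrow\ {\rm FillRad}\,\Wi M=\infty\ \Rightarrow\ \dim_{mc}\Wi M=n,
$$
where the filling radius is taken with rational coefficients. The last two properties are homological. Let $\pi=\pi_1(M)$. Dranishnikov proved that $\dim_{mc}\Wi M=n$ if and only if $[\Wi M]$ has nonzero image in $H_n^{lf}(E\pi;\Z)$, and he deduced that this property holds for $M$ if and only if it holds for $M\times S^1$ \cite[Theorems 5.4 and 5.7]{Dr1}. Brunnbauer and Hanke proved that the filling radius is infinite if and only if $[\Wi M]$ is nonzero in rational coarse homology \cite[\S2]{BH}. They left open whether this implies hypersphericity.

Weaker distinctions are known away from universal coverings. Guth found surfaces of large Urysohn width with no contracting map of nonzero degree to $S^2$ \cite{Gu}. In \cite{DFW} there are uniformly contractible metrics on Euclidean spaces that are not mod $k$ hypereuclidean. Our first result (Theorem~\ref{manifold}) answers the question of Brunnbauer and Hanke for universal coverings of closed manifolds:

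\medskip
{\em For every $n\ge4$ there is a closed oriented $n$-manifold $M$ such that $\Wi M$ has infinite filling radius and $\dim_{mc}\Wi M=n$, but $\Wi M$ is not hyperspherical and not even area-hyperspherical. The manifold $\Wi M\times\R$ is hyperspherical.}
\medskip

The reason lies in the asymptotic dimension of the fundamental group.

\begin{defin}[\cite{Gr2},\cite{BeD}]\label{asdim}
A metric space $X$ has $\as X\le k$ if for every $\epsilon>0$ there is an $\epsilon$-Lipschitz map of $X$ to a $k$-dimensional simplicial complex, realized in the standard simplex of $\ell_2$, such that the preimages of open stars of vertices are uniformly bounded.
\end{defin}

A group $\pi$ is {\em geometrically finite} if it has a finite classifying complex $B\pi$. Such groups satisfy $cd(\pi)\le\as\pi$ \cite{Dr2}, and their asymptotic dimension can be infinite \cite{Sa}. The Alexandroff theorem in dimension theory suggests that $\as\pi=cd(\pi)$ whenever $\as\pi$ is finite. Dranishnikov raised this problem in \cite{Dr2}. There he also asked whether the Morita formula $\as(\pi\times\Z)=\as\pi+1$ holds for finitely generated groups, and he disproved it for metric spaces of bounded geometry. Our second result (Theorem~\ref{group}) gives a negative answer to both questions:

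\medskip
{\em For every $n\ge2$ there is a group $\pi$ with a finite $n$-dimensional classifying complex such that}
$$cd(\pi)=n\qquad\text{\em and}\qquad\as\pi=\as(\pi\times\Z)=n+1.$$

The group $\pi$ is the kernel of a homomorphism of a CAT(0) group onto $\Z$. It is built from the infinite cyclic covering of a mapping torus with monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The two eigenvectors of this matrix produce two families of summable $n$-cycles in $E\pi$. An integral cochain that is small on both families has to vanish on them, and a contracting map to $S^n$ defines such a cochain.

Several ingredients come from earlier work. The finiteness proof uses the Morse theory of Bestvina and Brady \cite{BB}. Right-angled Artin groups of infinite flag complexes with group actions were used by Leary \cite{Le}. The idea of detecting asymptotic dimension by the arithmetic of bounded integral cochains, and the use of quantitative obstruction theory in \S5, are from \cite{Dr2}. Our treatment of area-contracting maps follows the proof in \cite{BH} that area-enlargeable manifolds are essential.

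In \S2 we reduce the problem to a property of cycles in $B\pi$. The group is defined in \S3, and the main step is done in \S4. The product with $\Z$ is treated in \S5, and the two results are derived in \S6.

\section{Contracting maps to spheres}

In this section $B\pi$ is a finite aspherical cube complex of dimension $n\ge2$ and $E\pi$ is its universal covering. Cellular chains are allowed to be infinite. We write $\|Y\|$ for the sum of the absolute values of the coefficients of a chain $Y$, and we call $Y$ {\em summable} if $\|Y\|<\infty$. The full preimage of a cycle $y$ in the universal covering is denoted by $\Wi y$. Since $\dim E\pi=n$, a nonzero $n$-cycle in $E\pi$ is nonzero in locally finite homology.

\begin{defin}
A finitely supported integral $n$-cochain $z$ on $E\pi$ is {\em $\eta$-small} if $|z(Y)|\le\eta\|Y\|$ for every summable real $n$-cycle $Y$. An integral $n$-cycle $y$ in $B\pi$ is {\em hidden} if there is $\eta>0$ such that $z(\Wi y)=0$ for all $\eta$-small $z$.
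\end{defin}

\begin{prop}\label{nomap}
Let $y$ be a hidden cycle. Let $K$ be either $B\pi$ or a smoothly triangulated closed $n$-manifold, and let $u:K\to B\pi$ be a cellular map that is an isomorphism on fundamental groups. Let $\kappa$ be an integral $n$-cycle in $K$ with $u_\#\kappa=ky$, $k\in\Z$.

Then there is $\epsilon>0$ with the following property. If a Lipschitz map $f:\Wi K\to S^n$ is constant outside a compact set, and the image of every cell of dimension $\ge2$ has volume at most $\epsilon$ (counted with multiplicity), then $f_*\Wi\kappa=0$.
\end{prop}

\begin{proof}
Let $K'\supset K\sqcup B\pi$ be the mapping cylinder of $u$. The pair $(K',K)$ is 2-connected, so there is a cellular retraction $K\cup K'^{(2)}\to K$. Lift it to the universal coverings and compose the induced chain map with $f_\#$. This assigns to every cell $e$ of $\Wi K\cup\Wi K'^{(2)}$ an integral current $F(e)$ in $S^n$, and $F$ commutes with the boundary. The mass of $F(e)$ is at most $C\epsilon$ when $\dim e\ge 2$. Here and below $C$ denotes constants independent of $f$. Also $F(e)=0$ for all but finitely many cells of positive dimension.

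For $2\le i\le n-1$ every integral $i$-cycle in $S^n$ of mass $a$ bounds an integral current of mass at most $Ca$ \cite{FF}. Using this we extend $F$ inductively over the remaining cells of dimensions $3,\dots,n$, and we put $F(e)=0$ whenever $F(\partial e)=0$. Both properties of $F$ are preserved.

If $\dim e=n+1$, then $F(\partial e)$ is an integral multiple of $[S^n]$ of mass at most $C\epsilon$. So it is zero if $\epsilon$ is small. Since $\Wi\kappa-k\Wi y$ is a boundary in $\Wi K'$, we obtain $f_\#\Wi\kappa=kF(\Wi y)$.

For an $n$-cell $e$ of $E\pi$ the current $F(e)$ is given by an integer valued density on $S^n$. Let $z(e)$ be the value of this density at a generic point, the same point for all $e$. Then $z$ is a finitely supported integral cochain. For every real $n$-cycle $Y$ in $E\pi$ the finite sum $F(Y)$ is a cycle, and hence $F(Y)=z(Y)[S^n]$. Comparing masses we see that $z$ is $C\epsilon$-small. Thus for small $\epsilon$ we have $F(\Wi y)=z(\Wi y)[S^n]=0$.
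\end{proof}

\begin{prop}\label{map}
Let $W$ be $E\pi$ or $E\pi\times\R$, and let $m=\dim W$. Suppose that $\as W\le m$. Then for every nonzero integral $m$-cycle $Z$ in $W$ and every $\epsilon>0$ there is an $\epsilon$-Lipschitz map $f:W\to S^m$, constant outside a compact set, with $f_*Z\ne0$.
\end{prop}

\begin{proof}
For every $\delta>0$ there is a proper $\delta$-Lipschitz projection $p:W\to N$ to the $m$-dimensional nerve of a uniformly bounded locally finite cover \cite{BeD}. The space $W$ is uniformly contractible. So by induction on skeleta one constructs a proper map $g:N\to W$ and a bounded homotopy between $gp$ and the identity, as in \cite[Theorem 2.2]{Dr1}. Therefore $p_*Z\ne0$ in $H^{lf}_m(N;\Z)$, and some $m$-simplex $\Delta$ occurs in $p_*Z$ with a nonzero coefficient.

Compose $p$ with the collapse $N\to\Delta/\partial\Delta$ and a standard degree one map $\Delta/\partial\Delta\to S^m$. The result is $C\delta$-Lipschitz, where $C$ depends only on $m$.
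\end{proof}

\begin{cor}\label{lower}
If $B\pi$ contains a nonzero hidden $n$-cycle, then $\as\pi>n$.
\end{cor}

\begin{proof}
Otherwise Proposition~\ref{map} for $Z=\Wi y$ contradicts Proposition~\ref{nomap} for $K=B\pi$ and $\kappa=y$.
\end{proof}

\section{A twisted Bestvina--Brady group}

Fix $n\ge2$. Let $\Sigma$ be a triangulated wedge of two $(n-1)$-spheres. Choose a self homotopy equivalence of $\Sigma$ that acts on $H_{n-1}(\Sigma)=\Z^2$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The eigenvalues of this matrix are $\mu^{\pm1}$ with $\mu>1$.

Take simplicial approximations $\Sigma'\to\Sigma$ of this map and of the identity, defined on the same subdivision $\Sigma'$. Glue their simplicial mapping cylinders \cite[\S2.C]{H} along the domains. We get a finite $n$-complex that contains two disjoint copies of $\Sigma$, and each copy is a deformation retract. Glue copies of this complex, indexed by $j\in\Z$, end to end, and pass to the barycentric subdivision. The result is a locally finite flag $n$-complex
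$$
L=\bigcup_{j\in\Z}L_j,\qquad L_{j-1}\cap L_j=\Sigma_j,
$$
with an automorphism $\phi$ such that $\phi(L_j)=L_{j+1}$. The subcomplexes $L_j$ and $\Sigma_j$ are full. The inclusions $\Sigma_j\subset L_j\supset\Sigma_{j+1}$ are homotopy equivalences. We write $L[i,j]=L_i\cup\dots\cup L_{j-1}$ and $L[i,i]=\Sigma_i$, and we allow infinite $i$ and $j$.

\begin{prop}\label{cycles}
The integral $n$-cycles of $L$ form a $\phi$-invariant lattice $\Lambda\cong\Z^2$ in the plane of real $n$-cycles. Every real $n$-cycle is a sum $c=c^++c^-$ of eigenvectors of $\phi$ such that
$$\|c^\pm|_{L_j}\|=\mu^{\pm j}\,\|c^\pm|_{L_0}\|\quad\text{for all }j.$$
\end{prop}

\begin{proof}
Since $\dim L_j=n$ and $H_n(L_j)=0$, the relative $n$-cycles of the pair $(L_j,\Sigma_j\sqcup\Sigma_{j+1})$ form the kernel of
$$H_{n-1}(\Sigma_j)\oplus H_{n-1}(\Sigma_{j+1})\to H_{n-1}(L_j).$$
This kernel is the graph of an isomorphism. Hence $c\mapsto\partial(c|_{L[0,\infty]})$ identifies the $n$-cycles of $L$ with $H_{n-1}(\Sigma_0)$, both over $\Z$ and over $\R$. Under this identification $\phi$ acts by the given matrix or by its inverse.
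\end{proof}

Let $A$ be the right-angled Artin group of $L$. It is generated by the vertices of $L$, and adjacent vertices commute. Let $h:A\to\Z$ take every generator to $1$. We identify a simplex $\rho$ of $L$ with the set of its vertices and also with their product in $A$. The number of its vertices is $|\rho|$.

Let $X$ be the universal covering of the Salvetti complex of $A$ \cite{Ch}. It is a contractible cube complex with the vertex set $A$. For every $a\in A$ and every simplex $\rho$ it has a $|\rho|$-dimensional cube $(a,\rho)$ with the vertices $a\tau$, $\tau\subset\rho$. If $\rho=[s_0,\dots,s_k]$ and $\rho_i=\rho\setminus s_i$, then
\begin{equation}\label{bd}
\partial(a,\rho)=\sum_i(-1)^i\big((as_i,\rho_i)-(a,\rho_i)\big).
\end{equation}
Every cube of positive dimension is a face of finitely many cubes.

Consider the semidirect product $G=A\rtimes\langle t\rangle$, where $tat^{-1}=\phi(a)$. It acts on $X$, with $t(a,\rho)=(\phi(a),\phi\rho)$. Extend $h$ to $G$ by $h(t)=1$.

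\begin{defin}
We put $\pi=\ker(h:G\to\Z)=\{bt^{-h(b)}\mid b\in A\}$. The {\em type} of a cube $(a,\rho)$ is the simplex $\phi^{h(a)}\rho$. Its {\em upper type} is the simplex $\phi^{h(a)+|\rho|}\rho$.
\end{defin}

The group $\pi$ acts freely on $X$ and transitively on its vertices. Two cubes of positive dimension lie in one orbit if and only if they have the same type.

Let $X[i,j]$ consist of all vertices and of all cubes whose type lies in $L[i,\infty]$ and whose upper type lies in $L[-\infty,j]$. The faces of $(a,\rho)$ are the cubes $(a\tau,\rho')$ with disjoint $\tau,\rho'\subset\rho$. So $X[i,j]$ is a $\pi$-invariant subcomplex. We define
$$E\pi=X[0,n+1],\qquad B\pi=E\pi/\pi .$$
A $k$-cube, $k\geq 1$, belongs to $E\pi$ if and only if its type lies in $L[0,n+1-k]$. Since $\dim\Sigma_0=n-1$, there are no $(n+1)$-cubes in $E\pi$. The $n$-cubes of $E\pi$ are those with the type in $L_0$. Thus $B\pi$ is a finite $n$-complex with one vertex.

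\begin{thm}\label{contr}
The complex $E\pi$ is contractible.
\end{thm}

\begin{proof}
Since $X$ is contractible, it suffices to show that for $j-i\ge n+1$ the inclusions of $X[i,j]$ in $X[i-1,j]$ and in $X[i,j+1]$ are homotopy equivalences.

For $a\in A$ let $Q_a$ be the union of the cubes $(a,\rho)$ with the type in $L_{i-1}$. Their upper types lie in $L[-\infty,i+n+1]$. Hence $X[i-1,j]$ is the union of $X[i,j]$ and all $Q_a$.

The space $Q_a$ is a cone over $L_{i-1}$ with the apex $a$. Its base is the union of the faces that do not contain $a$. These faces are vertices or have types in $L[i,\infty]$, so the base lies in $X[i,j]$. A cube of $Q_a$ that contains $a$ lies in $X[i,j]$ if and only if its type is in $\Sigma_i$. Thus $Q_a\cap X[i,j]$ is the mapping cone of the homotopy equivalence $\Sigma_i\subset L_{i-1}$. It is contractible, and hence it is a deformation retract of $Q_a$. Different $Q_a$ meet only inside $X[i,j]$, so these deformations can be done simultaneously.

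The second inclusion is treated in the same way. One groups the new cubes $(a,\rho)$ by the highest vertex $a\rho$ and uses upper types and the homotopy equivalence $\Sigma_j\subset L_j$.
\end{proof}

EXAMPLE. For $n=2$ the complex $B\pi$ is the presentation complex with generators $x_s$ for the vertices $s$ of $L_0\cup L_1$ and relations
$$x_s\,x_{\phi(s')}=x_{s'}\,x_{\phi(s)}\qquad\text{for the edges }[s,s']\subset L_0.$$

\begin{prop}\label{upper}
The group $G$ acts freely and cocompactly on a CAT(0) cube complex of dimension $n+1$, and $\as\pi\le n+1$.
\end{prop}

\begin{proof}
The group $G$ is the HNN extension of the right-angled Artin group of $L_0$ along the isomorphism $\phi$ between the groups of $\Sigma_0$ and $\Sigma_1$. The Salvetti complexes of $\Sigma_0$ and $\Sigma_1$ are $n$-dimensional locally convex subcomplexes of the Salvetti complex of $L_0$. Joining them by a cylinder we obtain a compact nonpositively curved cube complex of dimension $n+1$ with the fundamental group $G$ \cite[II.11]{BrH}. By Wright's theorem the asymptotic dimension of a CAT(0) cube complex does not exceed its dimension \cite{W}. Hence $\as\pi\le\as G\le n+1$.
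\end{proof}

\section{Obstruction to the inequality $\as\pi\le n$}

The type of an $(n+1)$-cube of $X$ lies in a unique $L_j$. We call this $j$ the {\em level} of the cube. For an $(n+1)$-cycle $Z$ in $X$ let $Z_+$ be its part on the levels $\ge0$, and define the {\em slice}
$$\Sl Z=\partial Z_+=-\partial(Z-Z_+).$$
By (\ref{bd}) the cubes of $\partial Z_+$ have types in $L[0,\infty]$, and the cubes of $\partial(Z-Z_+)$ have types in $L[-\infty,1]$. Hence $\Sl Z$ is an $n$-cycle in $E\pi$. Only cubes of levels $0$ and $1$ contribute to it, so
\begin{equation}\label{slice}
\|\Sl Z\|\le 2(n+1)\,\|Z|_{\text{levels }0,1}\|.
\end{equation}

For a vertex $s$ of $L$ consider the formal series
$$r_s^+=1+s+s^2+\cdots,\qquad r_s^-=-s^{-1}-s^{-2}-\cdots .$$
They satisfy
\begin{equation}\label{rays}
(1-s)\,r_s^\pm=1,\qquad(1-s^{-1})\,r_s^\pm=-s^{-1}.
\end{equation}
A {\em sign function} is a map $\xi$ from the vertices of $L$ to $\{+,-\}=\{\pm1\}$. A sign $\nu$ also denotes the constant sign function. For $a\in A$, a sign function $\xi$, and a real $n$-cycle $c=\sum c_\rho\rho$ of $L$ we define the {\em cone}
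$$
C(a,\xi,c)=\sum_\rho c_\rho\Big(a\prod_{s\in\rho}r_s^{\xi(s)},\ \rho\Big),
$$
where the symbol $(\ \cdot\ ,\rho)$ is extended linearly. The same formula makes sense for chains of any dimension. By (\ref{bd}) and (\ref{rays}), $\partial C(a,\xi,c)=-C(a,\xi,\partial c)=0$. So the cones are $(n+1)$-cycles.

Fix a basis $c_1,c_2$ of $\Lambda$. We call $\phi^{-h(a)}c_1,\phi^{-h(a)}c_2$ {\em the basis at $a$}. It is again a basis of $\Lambda$. By Proposition~\ref{cycles} there is a constant $C_0$ such that every element $c$ of the basis at any $a$ satisfies
$$\|c^\nu|_{L_j}\|\le C_0\,\mu^{\nu(j+h(a))},\qquad\nu=\pm .$$

\begin{prop}\label{summable}
There is a constant $C_1$ such that $\|\Sl C(b,\nu,c^\nu)\|\le C_1$ whenever $\nu=\pm$, $c$ belongs to the basis at $a$, and $|h(b)-h(a)|\le n+1$.
\end{prop}

\begin{proof}
The cubes of this cone over a simplex $\rho\subset L_j$ are indexed by vectors $k\in\Z_{\ge0}^{n+1}$. Let $|k|$ be the sum of the coordinates of $k$. The level of the cube is $j+h(b)+|k|$ for $\nu=+$, and it is $j+h(b)-|k|-n-1$ for $\nu=-$. For a given $k$ the level is $0$ or $1$ for two values of $j$, and for these values $\nu(j+h(a))\le n+2-|k|$. So the norm of the cone on the levels $0$ and $1$ is at most $2C_0\mu^{n+2}\sum_k\mu^{-|k|}<\infty$. Now apply (\ref{slice}).
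\end{proof}

The slices of other cones need not be summable. The next identity allows us to estimate cochains on them.

Fix a sign $\nu$ and a sign function $\xi$ for which the set $N=\{s\mid\xi(s)\ne\nu\}$ is finite. Let $\tau\subset N$ be a simplex, possibly empty. Define $\xi_\tau(s)=\xi(s)$ if $\tau\cup\{s\}$ is a simplex, and $\xi_\tau(s)=\nu$ otherwise. Note that $\xi_\emptyset=\xi$.

\begin{prop}\label{identity}
For all $a$ and $c$,
$$
\sum_{\tau\subset N}(-1)^{|\tau|}\,C(a\tau^{-\nu},\nu,c)=\sum_{\tau\subset N}(-1)^{|\tau|}\,C(a\tau^{-\nu},\xi_\tau,c).
$$
\end{prop}

\begin{proof}
We compare the terms over one $n$-simplex $\rho$. Group the simplices $\tau$ according to $\tau_1=\tau\setminus\rho$. Let $J$ be the set of $s\in\rho\cap N$ that are adjacent to all vertices of $\tau_1$. Since $L$ is flag, the group consists of the simplices $\tau_1\cup\tau_0$ with an arbitrary $\tau_0\subset J$. For each of them $\xi_\tau=-\nu$ on $J$ and $\xi_\tau=\nu$ on $\rho\setminus J$. Thus the group contributes
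$$
(-1)^{|\tau_1|}c_\rho\Big(a\tau_1^{-\nu}\prod_{s\in J}(1-s^{-\nu})\,r_s^{\nu}\prod_{s\in\rho\setminus J}r_s^\nu,\ \rho\Big)
$$
to the left hand side. Its contribution to the right hand side is the same expression with $r_s^{-\nu}$ in place of $r_s^\nu$ for $s\in J$. By (\ref{rays}) they are equal.
\end{proof}

Let $|a|$ be the word length in $A$. We say that $s^\nu$ is a {\em last letter} of $a$ if some shortest word for $a$ ends with $s^\nu$. We use the normal form theorem (see \cite{Ch}). A word is shortest if and only if no sequence of commutations brings a letter next to its inverse, and two shortest words for one element differ by commutations. It follows that the generators occurring in the last letters of $a$ form a simplex $\sigma(a)$, and each of them occurs with one sign only.

We call a pair $(a,\xi)$ {\em outward} if $\xi(s)=\nu$ for every last letter $s^\nu$ of $a$. This prescribes $\xi$ on $\sigma(a)$ and leaves it arbitrary elsewhere.

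\begin{prop}\label{outward}
Let $(a,\xi)$ be outward.

(1) All vertices of the cubes of $C(a,\xi,c)$ have length at least $|a|$.

(2) In the notation of Proposition~\ref{identity}, the pair $(a\tau^{-\nu},\xi_\tau)$ is outward and $|a\tau^{-\nu}|=|a|+|\tau|$.
\end{prop}

\begin{proof}
Let $w=\prod_{s\in\rho}s^{\xi(s)k_s}$, where $\rho$ is a simplex and $k_s\ge0$. No letter of $w$ is inverse to a last letter of $a$. Hence $|aw|=|a|+\sum k_s$. This proves (1) and the equality in (2).

A last letter of $a\tau^{-\nu}$ is either $s^{-\nu}$ with $s\in\tau$, or a last letter of $a$ whose generator $s$ is adjacent to all vertices of $\tau$. In both cases its sign is $\xi(s)$, and $\tau\cup\{s\}$ is a simplex. So its sign is $\xi_\tau(s)$.
\end{proof}

\begin{thm}\label{gap}
There is $\eta>0$ such that every $\eta$-small cochain $z$ on $E\pi$ satisfies $z(\Sl C(a,\xi,c))=0$ for all outward pairs $(a,\xi)$ and all real $n$-cycles $c$ of $L$.
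\end{thm}

\begin{proof}
Let $d$ be the maximal number of vertices in the closed star of a vertex of $L$ plus $n+1$. Put $\eta=1/(5\cdot2^dC_1)$. Let $z$ be $\eta$-small, and denote
$$F(a,\xi,c)=z(\Sl C(a,\xi,c)).$$
This function is linear in $c$, and it takes integer values for $c\in\Lambda$. It depends only on the coefficients of the cone on the finitely many $(n+1)$-cubes that have a face in the support of $z$. Therefore it depends on finitely many values of $\xi$. By Proposition~\ref{outward}(1) it vanishes on outward pairs with sufficiently large $|a|$.

We argue by downward induction on $|a|$. Assume that $F$ vanishes on all outward pairs $(b,\xi)$ with $|b|>|a|$. In the following three steps $c$ is an element of the basis at $a$.

\smallskip
{\em Step 1. If $(a,\xi)$ is outward and $\xi$ differs from the constant $\nu$ at no more than $d$ vertices, then $|F(a,\xi,c^\nu)|\le1/5$.}

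Apply $z\circ\Sl$ to the identity of Proposition~\ref{identity} for the cycle $c^\nu$. By Proposition~\ref{outward}(2) and the induction assumption, the terms with $\tau\ne\emptyset$ on the right hand side vanish. Hence
$$F(a,\xi,c^\nu)=\sum_{\tau\subset N}(-1)^{|\tau|}F(a\tau^{-\nu},\nu,c^\nu).$$
There are at most $2^d$ terms. By Proposition~\ref{summable} each of them is at most $\eta C_1$ in absolute value.

\smallskip
{\em Step 2. The number $F(a,\xi,c)$ is the same for all $\xi$ such that $(a,\xi)$ is outward.}

Let $(a,\xi)$ be outward and let $s\notin\sigma(a)$. We use a prime to denote the change of a sign function at the single vertex $s$. The difference $C(a,\xi,\cdot)-C(a,\xi',\cdot)$ involves only the simplices that contain $s$. So it depends only on the values of $\xi$ on the closed star of $s$. For $\nu=\pm$ let $\xi^\nu$ be equal to $\xi$ on this star and on $\sigma(a)$, and equal to $\nu$ elsewhere. Then
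$$
F(a,\xi,c)-F(a,\xi',c)=\sum_{\nu=\pm}\big(F(a,\xi^\nu,c^\nu)-F(a,(\xi^\nu)',c^\nu)\big).
$$
The left hand side is an integer. By Step 1 the right hand side is at most $4/5$ in absolute value. So both sides are zero. Since $F$ depends on finitely many values of $\xi$, the claim follows.

By linearity the claim of Step 2 holds for all real cycles, in particular for $c^+$ and $c^-$.

\smallskip
{\em Step 3.} Let $(a,\xi)$ be outward. Now let $\xi^\nu$ be equal to $\xi$ on $\sigma(a)$ and to $\nu$ elsewhere. By Step 2,
$$F(a,\xi,c)=F(a,\xi^+,c^+)+F(a,\xi^-,c^-).$$
The left hand side is an integer, and by Step 1 the right hand side is at most $2/5$ in absolute value. Thus $F(a,\xi,c)=0$ for both elements of the basis at $a$, and hence for all real cycles. This completes the induction.
\end{proof}

\begin{cor}\label{hidden}
The complex $B\pi$ contains a nonzero hidden $n$-cycle $y$.
\end{cor}

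\begin{proof}
Choose $c\in\Lambda$ and an $n$-simplex $\rho=[s_0,\dots,s_n]\subset L_0$ with $c_\rho\ne0$. Let $P\cong\Z^{n+1}$ be the subgroup of $A$ generated by the vertices of $\rho$. Put $\Phi=\sum_{a\in P}(a,\rho)$. Let $\xi$ run over the $2^{n+1}$ sign functions that are equal to $+$ outside $\rho$. Since $r_s^+-r_s^-=\sum_{k\in\Z}s^k$, we have
$$\sum_\xi\Big(\prod_{s\in\rho}\xi(s)\Big)\,C(1,\xi,c)=c_\rho\Phi .$$
Indeed, the terms over any other $n$-simplex cancel, because that simplex misses a vertex of $\rho$.

All pairs $(1,\xi)$ are outward. So $z(\Sl\Phi)=0$ for every $\eta$-small $z$, where $\eta$ is from Theorem~\ref{gap}. Translates of $\eta$-small cochains are $\eta$-small. Hence $z(g\Sl\Phi)=0$ for all $g\in\pi$.

Let $T=P\cap\ker h\subset\pi$. The chain $\Phi_+$ consists of the cubes with $h(a)\ge0$. So by (\ref{bd}),
$$\Sl\Phi=-\sum_{a\in T}\sum_i(-1)^i(a,\rho_i).$$
Let $y$ be the image of $\sum_i(-1)^i(1,\rho_i)$ in $B\pi$. These cubes have different types, so $y\ne0$. We have the locally finite sum
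$$\Wi y=-\sum_{gT\in\pi/T}g\Sl\Phi .$$
Therefore $y$ is a cycle, and $z(\Wi y)=0$ for every $\eta$-small $z$.
\end{proof}

\section{Product with the line}

The obstruction of \S4 disappears after multiplication by $\R$, since a top-dimensional cochain can be spread out along the new direction. Here we prove the statement that is needed for our group.

\begin{prop}\label{product}
Let $B\pi$ be a finite aspherical $n$-complex with one vertex, $n\ge2$, and let $\as\pi\le n+1$. Then $\as(\pi\times\Z)\le n+1$.
\end{prop}

\begin{proof}
Put $\Gamma=\pi\times\Z$ and $m=n+2$. Then $\as\Gamma\le m$ \cite{BeD}. We identify $\Gamma$ with the vertex set of the $(m-1)$-complex $E\pi\times\R$ and use the path metric of the 1-skeleton. The letter $C$ denotes constants that depend only on $m$. Given a small $\delta>0$, we construct a $C\delta$-Lipschitz map of $\Gamma$ to an $(m-1)$-complex as in Definition~\ref{asdim}.

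\smallskip
{\em Step 1. Two scales.} Take a $\delta$-Lipschitz map $q:\Gamma\to N$ to an $m$-complex as in Definition~\ref{asdim}. We may assume that $N$ is the union of the carriers of the points $q(g)$. For every vertex $v$ of $N$ choose $g_v\in\Gamma$ in the preimage of its open star. Order the vertices of $N$. Then every simplex of $N$ defines a tuple of points $g_v$. Let $D$ be a bound for the diameters of these tuples and of the preimages of open stars.

Let $S_*$ be the standard free resolution of $\Z$ over $\Z\Gamma$, where $S_i$ is generated by the $(i+1)$-tuples in $\Gamma$. Let $C_*$ be the complex of finite cellular chains of $E\pi\times\R$. Choose equivariant chain maps $\alpha:S_*\to C_*$ and $\beta:C_*\to S_*$ and an equivariant homotopy $H$ with
$$1-\beta\alpha=\partial H+H\partial .$$
By equivariance there is an integer $K\ge D$, also larger than the diameters of cells, with the following properties. For every tuple $\sigma$ of diameter $\le D$ with at most $m+1$ entries, the chains $\alpha\sigma$ and $H\sigma$ have norm $\le K$ and lie in the $K$-neighborhood of $\sigma$. For every cell $e$ the chain $\beta e$ lies in the $K$-neighborhood of $e$.

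Put $R=10K$. Take an $\epsilon$-Lipschitz map $p=(p_v):\Gamma\to P$ to an $m$-complex as in Definition~\ref{asdim}, where $\epsilon$ is sufficiently small in terms of $m$ and $K$. Let $\ell(g)$ be a vertex of $P$ at which the coordinate $p_v(g)$ is maximal. Put $\lambda=1/(2m+2)$. Let $\psi(g)\in P$ have coordinates proportional to $\max\{p_v(g)-\lambda,0\}$. The map $\psi$ is $C\epsilon$-Lipschitz.

If $v=\ell(g)$ or $v$ is in the support of $\psi(g)$, then $p_v(g)>\lambda$. We may assume that $3\epsilon R<\lambda$. So for a tuple $(g_i)$ of diameter $\le R$ all points $\ell(g_i)$ and $\psi(g_i)$ lie in the carrier of $p(g_0)$. In particular, $v\mapsto\ell(g_v)$ is a simplicial map $N\to P$. We denote it by $\ell$ as well.

\smallskip
{\em Step 2. The obstruction cocycle has a bounded integral primitive.} Fix an oriented $m$-simplex $\Delta$ of $P$. For points $x_0,\dots,x_m$ in a common simplex of $P$ let $V(x_0,\dots,x_m)$ be the determinant of their coordinates at the vertices of $\Delta$. It is the normalized oriented volume if the points lie in $\Delta$, and it is zero otherwise. Hence $V$ is a cocycle and $|V|\le1$.

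On tuples of diameter $\le R$ define the cochains $o=\ell^*V$, $\omega=\psi^*V$, and
$$
\theta(g_0,\dots,g_{m-1})=\sum_i(-1)^iV\big(\psi(g_0),\dots,\psi(g_i),\ell(g_i),\dots,\ell(g_{m-1})\big).
$$
Then $o$ is an integral cocycle, $|\omega|\le(C\epsilon R)^m\le1/K$, and $|\theta|\le m$. By the prism formula, $\theta\partial=o-\omega$. If $o$ or $\theta$ is nonzero on a tuple, then every vertex $v$ of $\Delta$ has $p_v>\lambda$ at some entry of the tuple. So the $2R$-neighborhood of the tuple lies in $U_\Delta=p^{-1}({\rm Int}\,\Delta)$.

The real cochain $\theta\beta$ is defined on the top cells $e\times[j,j+1]$ of $E\pi\times\R$. Divide $\R$ into blocks of $K$ consecutive unit intervals. For every $n$-cell $e$ and every block take the sum of the values of $\theta\beta$ over the block. Put the integer part of this sum on the first cell of the block, and distribute the fractional part evenly over the block. This defines an integral cochain $\zeta$ and a real cochain $\chi$ with $|\chi|\le1/K$. The cochain $\theta\beta-\zeta-\chi$ has zero sum over every block. Hence
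$$\theta\beta=\zeta+\chi+u\partial,$$
where $u$ is supported on the cells $e\times\{j\}$ inside those blocks on which $\theta\beta\ne0$.

Put $w=u\alpha+\theta H$. On the tuples of diameter $\le D$ we obtain
$$
\theta=\theta\beta\alpha+\theta\partial H+\theta H\partial=\zeta\alpha+\chi\alpha+oH-\omega H+w\partial .
$$
Define the integral $(m-1)$-cochain
$$
b=\zeta\alpha+oH+\lfloor w\rfloor\partial=\theta-\chi\alpha+\omega H-(w-\lfloor w\rfloor)\partial .
$$
The second expression shows that $|b|\le2m+2$. Since $\alpha=0$ in degree $m$, the first expression gives $b\partial=oH\partial=o$. Moreover, if $b(\sigma)\ne0$, then $\sigma$ is within distance $5K$ of a tuple on which $o$ or $\theta$ is nonzero. Hence the $D$-neighborhood of $\sigma$ lies in $U_\Delta$.

We regard $o=o_\Delta$ and $b=b_\Delta$ as simplicial cochains on $N$.

\smallskip
{\em Step 3. Deformation to the $(m-1)$-skeleton.} We define a map $r:N\to P^{(m-1)}$. The sets $U_\Delta$ are disjoint. So for a simplex $\tau$ of $N$ there is at most one $\Delta$ such that $o_\Delta(\tau)\ne0$ or $b_\Delta$ is nonzero on a face of $\tau$. For this $\Delta$ we have $\ell(\tau)\subset\Delta$. If there is no such $\Delta$, then $\ell(\tau)\subset P^{(m-1)}$, and we put $r=\ell$ on $\tau$.

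On an $(m-1)$-simplex $\sigma$ with $b_\Delta(\sigma)\ne0$ we change $\ell:\sigma\to\partial\Delta$ relative to $\partial\sigma$ by a spheroid of degree $-b_\Delta(\sigma)$. Then on the boundary of each remaining $m$-simplex $\tau$ we have a map to $\partial\Delta$ of degree $o_\Delta(\tau)-b_\Delta(\partial\tau)=0$. We extend it to a map $\tau\to\partial\Delta$.

Since $|b_\Delta|\le2m+2$, only finitely many extension problems occur up to simplicial isomorphism, and their list depends only on $m$. We fix a piecewise linear solution for each of them, first in dimension $m-1$ and then in dimension $m$. Thus $r$ is $C$-Lipschitz on every simplex.

If $g,g'\in\Gamma$ are adjacent, then the common face of the carriers of $q(g)$ and $q(g')$ contains a point within $C\delta$ of both. So $rq$ is $C\delta$-Lipschitz. Finally, $r(\tau)$ lies in the carrier of $p(g_v)$ for every vertex $v$ of $\tau$. Therefore the preimage of an open star under $rq$ lies in the $D$-neighborhood of its preimage under $p$. These preimages are uniformly bounded.
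\end{proof}

\section{Large manifolds that are not hyperspherical}

\begin{thm}\label{group}
For every $n\ge2$ the group $\pi$ of \S3 has a finite $n$-dimensional classifying complex, and
$$cd(\pi)=n,\qquad\as\pi=\as(\pi\times\Z)=n+1.$$
It is a normal subgroup with the quotient $\Z$ in a group that acts freely and cocompactly on a CAT(0) cube complex.
\end{thm}

\begin{proof}
By Theorem~\ref{contr} the finite $n$-complex $B\pi$ is aspherical. By Corollary~\ref{hidden} it contains a nonzero $n$-cycle, so $cd(\pi)=n$. Corollaries~\ref{lower} and~\ref{hidden} give $\as\pi>n$. Proposition~\ref{upper} gives $\as\pi\le n+1$ and the last assertion. By Proposition~\ref{product},
$$n+1=\as\pi\le\as(\pi\times\Z)\le n+1.\qedhere$$
\end{proof}

\begin{thm}\label{manifold}
For every $n\ge4$ there is a closed oriented smooth $n$-manifold $M$ with the fundamental group $\pi$ such that for any metric lifted from $M$:

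1. $\dim_{mc}\Wi M=n$ and $\Wi M$ has infinite filling radius;

2. $\Wi M$ is not area-hyperspherical, and in particular it is not hyperspherical;

3. $\Wi M\times\R$ is hyperspherical.
\end{thm}

\begin{proof}
Let $y$ be the cycle from Corollary~\ref{hidden}. By Thom's theorem there are a closed oriented smooth manifold $M$ and a map $u:M\to B\pi$ with $u_*[M]=k[y]$, $k\ne0$. Since $n\ge4$ and $\pi$ is finitely presented, surgeries on 0-spheres and circles make $M$ connected and $u$ an isomorphism on fundamental groups. They do not change the class $u_*[M]$. We triangulate $M$ and take $u$ to be cellular and Lipschitz. Its lift $\Wi u:\Wi M\to E\pi$ is a quasi-isometry, and
$$\Wi u_*[\Wi M]=k[\Wi y]\ne0\quad\text{in }H_n^{lf}(E\pi;\Q).$$

1. By \cite[Theorem 5.4]{Dr1} a nonzero image of $[\Wi M]$ in $H^{lf}_n(E\pi;\Z)$ implies that $\dim_{mc}\Wi M=n$. The locally finite homology of the uniformly contractible complex $E\pi$ coincides with its coarse homology \cite{Roe}. So $[\Wi M]$ is nonzero in rational coarse homology. By \cite[\S2]{BH} the filling radius of $\Wi M$ is infinite.

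2. A smooth map that multiplies areas by at most $\epsilon\le1$ multiplies $i$-dimensional volumes by at most $\epsilon^{i/2}\le\epsilon$ for $i\ge2$. The simplices of $\Wi M$ have uniformly bounded volumes. Apply Proposition~\ref{nomap} to $K=M$ and its fundamental cycle. It shows that for small $\epsilon$ every such map $\Wi M\to S^n$ that is constant outside a compact set has degree zero.

3. By Theorem~\ref{group}, $\as(E\pi\times\R)=n+1$. Proposition~\ref{map} gives maps $E\pi\times\R\to S^{n+1}$ with arbitrarily small Lipschitz constants that are constant outside compact sets and nonzero on the cycle $\Wi y\times\R$. Their compositions with the proper Lipschitz map $\Wi u\times1$ have nonzero degree.
\end{proof}

REMARK. By Theorem~\ref{manifold}, hypersphericity of $\Wi M$ is not determined by the vanishing of $[\Wi M]$ in $H^{lf}_n(E\pi)$, and it does not pass from $M\times S^1$ to $M$. So the two properties of the macroscopic dimension from \cite{Dr1} that were quoted in the introduction both fail for hypersphericity. The manifolds $M$ are not aspherical. Our argument does not decide whether the universal covering of every closed aspherical manifold is hyperspherical.

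\end{document}
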